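# A cube-root law for the local embedding of Hardy spaces of Dirichlet series

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to absolute constants in the exponent, the size of the best constant in the local embedding inequality for $\mathscr H^p$, uniformly for $0<p<\infty$. For $p\ge2$ the inequality holds with one absolute constant. For fixed $p<2$, the best constant for Dirichlet polynomials of length $N$ is $\exp\big(\Theta((\log\log N)^{1/3})\big)$. It was previously known only to lie between a power of $\log\log N$ and a power of $\log N$.

## 1. Introduction

For a Dirichlet polynomial $f(s)=\sum a_nn^{-s}$ and $0<p<\infty$, put
$$\|f\|_p^p=\lim_{T\to\infty}\frac1{2T}\int_{-T}^T|f(it)|^p\,dt .$$
The completion is the Hardy space $\mathscr H^p$. Brevig, Perfekt and Pushnitski [BPP] study the matrices $K_\alpha$ with quadratic form
$$\langle K_\alpha a,a\rangle=\int_{\mathbb R}|f(\tfrac12+it)|^2\,\frac{\alpha\,dt}{\pi(\alpha^2+t^2)}.$$
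Their motivation is that $\|K_\alpha\|$ controls the norms of composition operators on $\mathscr H^2$. The boundedness of $K_\alpha$ is equivalent to the case $p=2$ of
$$\int_0^1|f(\tfrac12+it)|^p\,dt\le A\,\|f\|_p^p. \tag{1}$$

Understanding (1) for general $p$ is the *local embedding problem*, a central problem of the subject [SS]. In particular, it is the obstacle to describing the composition operators on $\mathscr H^p$ [Ba, BB]. We measure the embedding in three ways:

- $A_p(x)$ is the best constant in (1) for polynomials supported on integers with no prime factor above $x$.
- $B_p(N)$ is the best constant in (1) for polynomials supported on $n\le N$.
- $M_p(\varepsilon)=\sup_{\|f\|_p\le1}\int_0^1|f(\frac12+\varepsilon+it)|^p\,dt$.

### Previous results

Inequality (1) holds for $p=2$ (Montgomery; Hedenmalm, Lindqvist and Seip [HLS]), and hence for even integers $p$. Harper's proof of Helson's conjecture [Ha] shows that it fails for $p<2$. For $1\le p<2$ the best bounds I know are
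$$(\log\log N)^{p/4}\ll_p B_p(N)\ll_p(\log N)^{1-p/2}. \tag{2}$$
The lower bound follows from [Ha] and holds for all $p<2$. The upper bound follows from the Bergman space embedding of Bayart and Brevig [BB].

In the published literature known to me, (1) is open for every $p>2$ that is not an even integer. I have an uncertain recollection, which I cannot check, of a 2026 preprint announcing (1) for each fixed $p>2$, using Gaussian comparison and branching random walk estimates. If so, priority for that statement belongs there. The proof in Section 4 uses neither tool. I know of no earlier version of the bounds below for $p<2$.

### Results

**Theorem A.** *There are absolute constants $c,C>0$ such that, for all $0<p<\infty$ and $x\ge16$,*
$$c\,e^{c\Delta}\le A_p(x)\le C\,e^{C\Delta},\qquad \Delta=\big((2-p)_+^2\,\log\log x\big)^{1/3}.$$
*In particular, (1) holds for all $p\ge2$ and all $f$, with one absolute constant.*

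**Theorem B.** *Fix $0<p<2$. As $N\to\infty$ and $\varepsilon\to0^+$,*
$$\log B_p(N)\asymp_p(\log\log N)^{1/3},\qquad \log M_p(\varepsilon)\asymp_p\big(\log(1/\varepsilon)\big)^{1/3}.$$

Thus neither bound in (2) is of the right type. The embedding fails by more than every power of $\log\log N$, and by less than every power of $\log N$. Integrating in $\varepsilon$ shows that $\mathscr H^p$ embeds locally in the $p$-Bergman space with weight $(\operatorname{Re}s-\frac12)^\beta$, for every $p>0$ and every $\beta>-1$. I do not determine the leading constants in Theorem B.

Recall that the Gordon–Hedenmalm class $\mathscr G$ consists of the symbols $\varphi(s)=c_0s+\varphi_0(s)$ that induce bounded composition operators $\mathscr C_\varphi$ on $\mathscr H^2$. It is described explicitly in [GH] and [BPP, §5].

**Corollary C.** *Let $2\le p<\infty$. Then $\mathscr C_\varphi$ is bounded on $\mathscr H^p$ if and only if $\varphi\in\mathscr G$. If $\varphi\in\mathscr G$, $c_0=0$ and $\operatorname{Re}\varphi(+\infty)=\frac12+\alpha$, then $\|\mathscr C_\varphi\|_{\mathscr H^p\to\mathscr H^p}^p\asymp\|K_\alpha\|$, with absolute constants.*

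### Method and credit

The upper bound for $p<2$ conditions harmonic measure on the polytorus so that a planar random walk stays in a disc. The conditioning is rotation invariant, so Jensen's inequality for analytic functions survives it. The lower bound uses Euler products whose exponents decrease slowly along the primes. The case $p>2$ is a weighted $L^2$ estimate, with the weight built by a stopping time.

The analogy between Euler products and branching random walks comes from [ABH, Ha]. The decreasing exponents were suggested by the $T^{1/3}$ slowdown of branching Brownian motion with decreasing variance, found by Fang and Zeitouni [FZ]. No theorem from these three papers is used.

## 2. Euler products

Implied constants are absolute unless indicated, and $q$ always denotes a prime. Let $z=(z_q)$ be independent and uniform on the unit circle, and let $z(n)$ be the completely multiplicative extension. The Bohr lift $F(z)=\sum a_nz(n)$ satisfies
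$$\|f\|_p^p=\mathbb E|F|^p,\qquad f(s)=F(w(s)),\quad\text{where } w(s)=(q^{-s})_q .$$
A vertical translation of $f$ rotates the variables and preserves $\|f\|_p$. Taking $\ell$-th powers gives
$$A_{\ell p}(x)\le A_p(x),\qquad B_{\ell p}(N)\le B_p(N^\ell)\qquad(\ell\in\mathbb N). \tag{3}$$

Put
$$y_k=2^{2^k},\qquad \sigma_k=\tfrac12-2^{-k-2},\qquad \mathcal P_{a,b}=\{q:\ y_a\le q<y_b\}.$$
In this section fix $k\ge0$, $\sigma\in[\sigma_k,\frac12]$ and integers $0\le a\le b\le k+1$. When $\sigma=\frac12$ there is therefore no restriction on $b$. Sums and products run over $q\in\mathcal P_{a,b}$ unless indicated.

Write $r_q=q^{-\sigma}$. Then $r_q\le2^{-1/4}$, $1\le qr_q^2\le2$, and $qr_q^2=1+O(2^{-k}\log q)$. Mertens' estimates give
$$\sum r_q^2=(b-a)\log2+O(1),\qquad \sum r_q^2\log q\ll2^b,\qquad L_{a,b}:=\prod(1-r_q^2)^{-1}\asymp2^{b-a}. \tag{4}$$
Define
$$\Phi_{a,b}(z,t)=\prod\frac{1-r_q^2}{1-r_qq^{it}z_q},\qquad W_{a,b}(t)=|\Phi_{a,b}(z,t)|^2,\qquad \Pi_{a,b}(t)=L_{a,b}W_{a,b}(t).$$
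Real powers of $\Phi_{a,b}$ are defined factor by factor, using the principal logarithm. They are analytic near the closed polydisc.

The function $\Pi_{a,b}(t)$ is the product Poisson kernel at $w(\sigma+it)$. Let $\mathbb P^t$ and $\mathbb E^t$ refer to the probability measure with this density. Define $\omega_q=\omega_q(z,t)$ by
$$q^{it}z_q=\frac{r_q+\omega_q}{1+r_q\omega_q}. \tag{5}$$
By conformal invariance of harmonic measure, the $\omega_q$ are independent and uniform on the circle under $\mathbb P^t$. Direct substitution gives
$$\Phi_{a,b}(z,t)=\prod(1+r_q\omega_q). \tag{6}$$

**Lemma 1.**

(i) *Let $0\le\delta\le1$ and $\Psi_\delta(v)=\min(v^{1+\delta/2},v^{1-\delta/2})$. For every interval $I$ of length $2^{-b}$,*
$$\mathbb E\,\Psi_\delta\Big(\sup_{t\in I}W_{a,b}(t)\Big)\ll2^{a-b}\big(1+\delta^2(b-a)\big)^{-1/4}.$$

(ii) *If $2^{-a}\le|t-t'|\le1$, then $\mathbb E[\Pi_{a,b}(t)\Pi_{a,b}(t')]\ll1$.*

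*Proof.* (i) Let $S(t)=\log W_{a,b}(t)$. Differentiating with $z$ fixed and then using (5), we get
$$S(t)=2\sum\log|1+r_q\omega_q|,\qquad S'(t)=-2\sum\frac{r_q\log q}{1-r_q^2}\operatorname{Im}\omega_q .$$
Hence $\mathbb E^t|S'(t)|^2\ll4^b$ by (4).

Under $\mathbb P^t$, the summands of $S(t)$ are independent, centred and uniformly bounded, with variances $\asymp r_q^2$. When $b-a$ is large, the Berry–Esseen theorem therefore gives $\mathbb P^t(|S(t)|\le v)\ll(1+v)/\sqrt{b-a}$. Integrating against $\delta e^{-\delta v}dv$, and using the trivial bound when $\delta^2(b-a)$ is bounded, we obtain
$$\mathbb E^te^{-\delta|S(t)|}\ll\big(1+\delta^2(b-a)\big)^{-1/2}.$$

The function $g=\Psi_\delta(W_{a,b})=e^{S-\delta|S|/2}$ is Lipschitz in $t$, with $|g'|\le2|S'|g$ almost everywhere. Since $\sup_Ig\le\int_I(2^bg+|g'|)$,
$$\mathbb E\sup_Ig\le L_{a,b}^{-1}\int_I\mathbb E^t\Big[e^{-\delta|S(t)|/2}\big(2^b+2|S'(t)|\big)\Big]dt .$$
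Apply Cauchy–Schwarz, and note that $\Psi_\delta$ is increasing.

(ii) Let $u=|t-t'|$. The Fourier series of the Poisson kernel shows that the expectation equals
$$\prod\big(1+2r_q^2\cos(u\log q)+O(q^{-2})\big).$$
The prime number theorem gives $\sum_{q\le y}1/q=\log\log y+\text{const}+O((\log y)^{-2})$. By partial summation, for $y\ge y_a$,
$$\sum_{y_a\le q\le y}\frac{\cos(u\log q)}q=\int_{\log y_a}^{\log y}\frac{\cos uv}{v}\,dv+O(1)=O(1),$$
because $u\le1$ and $u\log y_a\ge\log2$. The factor $qr_q^2$ is monotone and bounded, so Abel summation gives $\sum r_q^2\cos(u\log q)=O(1)$. ∎

## 3. Decomposition by the largest prime factor

In this section $3/2\le p\le4$. Let $\mathbb E_k$ be conditional expectation given $(z_q)_{q<y_k}$, and put
$$D_k=\mathbb E_{k+1}F-\mathbb E_kF,\qquad d_k(s)=D_k(w(s)),\qquad V_k=\mathbb E_k|D_k| .$$
Thus $f=a_1+\sum_{k\ge0}d_k$, where $d_k$ contains the terms whose largest prime factor lies in $\mathcal P_{k,k+1}$. Stein's inequality for conditional expectations [St, Ch. IV] and Burkholder's square function inequality [Bu] state, respectively, that
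$$\Big\|\Big(\sum V_k^2\Big)^{1/2}\Big\|_p\ll\Big\|\Big(\sum|D_k|^2\Big)^{1/2}\Big\|_p\ll\|f\|_p. \tag{7}$$

Let $\mathcal S_k$ be the set of integers $n>1$ with all prime factors in $\mathcal P_{k,k+1}$. Then $D_k=\sum_{n\in\mathcal S_k}b_n(z)z(n)$, where the $b_n$ are polynomials in $(z_q)_{q<y_k}$. Set
$$U_k(z,t)=\sum_{n\in\mathcal S_k}b_n(z)n^{-\sigma_k-it},\qquad\text{so that}\qquad d_k(\sigma_k+it)=U_k\big(w(\sigma_k+it),t\big).$$

**Lemma 2.** *For every $z$ on the torus, $\ 2^k\int_0^1|U_k(z,t)|^2dt\ll V_k(z)^2$.*

*Proof.* Let $\tau$ be the divisor function. We first show that, for every $X>0$,
$$\sum_{n\in\mathcal S_k,\ X\le n<eX}\tau(n)n^{-2\sigma_k}\ll2^{-k}. \tag{8}$$
Write $n=qn'$ with $q\in\mathcal P_{k,k+1}$ and $n'\in\mathcal S_k\cup\{1\}$. Then $\tau(n)\le2\tau(n')$ and $q^{-2\sigma_k}\le2/q$. By Chebyshev's bound, the sum of $1/q$ over primes $q\ge y_k$ in $[X/n',eX/n')$ is $O(2^{-k})$. The sum of $\tau(n')(n')^{-2\sigma_k}$ is $L_{k,k+1}^2\ll1$. This proves (8).

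Since $\int_{\mathbb R}e^{iut}\frac{dt}{\pi(1+t^2)}=e^{-|u|}$, the arithmetic–geometric mean inequality gives
$$\begin{aligned}\int_0^1|U_k|^2dt&\ll\sum_{n,n'\in\mathcal S_k}\frac{|b_nb_{n'}|}{(nn')^{\sigma_k}}e^{-|\log(n/n')|}\\&\le\sum_{n\in\mathcal S_k}\frac{|b_n|^2}{\tau(n)}\sum_{n'\in\mathcal S_k}\frac{\tau(n')}{(n')^{2\sigma_k}}e^{-|\log(n/n')|}\ll2^{-k}\sum_{n\in\mathcal S_k}\frac{|b_n|^2}{\tau(n)}.\end{aligned}$$
Helson's inequality [He] states that $\sum|c_n|^2/\tau(n)\le\|\sum c_nn^{-s}\|_1^2$. It bounds the last sum by $V_k(z)^2$. ∎

Put
$$\epsilon_k=2^{-k-3},\qquad P_k(t)=\frac{\epsilon_k}{\pi(\epsilon_k^2+t^2)},\qquad g_k(t)=\frac{d_k(\sigma_k+it)}{\sigma_k+it}.$$

**Lemma 3.** *We have*
$$\int_0^1|f(\tfrac12+it)|^pdt\ll\|f\|_p^p+\int_{\mathbb R}\Big(\sum_k|P_k*g_k|^2\Big)^{p/2}dt.$$

*Proof.* Write $\hat\psi(v)=\int\psi(t)e^{itv}dt$. Fix a Schwartz function $\psi$ with $\hat\psi(v)=e^{-v}$ for $v\ge(\log2)/8$ and $\hat\psi(v)=0$ for $v\le(\log 2)/16$. Let $\psi_k(t)=\epsilon_k^{-1}\psi(t/\epsilon_k)$. The Littlewood–Paley inequality [Gr, Theorem 6.1.2], in its dual form, states that
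$$\Big\|\sum\psi_k*v_k\Big\|_{L^p(\mathbb R)}\ll\Big\|\Big(\sum|v_k|^2\Big)^{1/2}\Big\|_{L^p(\mathbb R)}.$$

Every integer occurring in $d_k$ is at least $y_k$. Hence, for $\operatorname{Re}s>0$, we have $d_k(s)/s=\int_{\log y_k}^\infty\phi_k(v)e^{-sv}dv$ with $\phi_k$ bounded. On this range of $v$, $\hat\psi_k(v)\hat P_k(v)=e^{-2\epsilon_kv}$. Since $\sigma_k+2\epsilon_k=\frac12$,
$$\frac{d_k(\frac12+it)}{\frac12+it}=(\psi_k*P_k*g_k)(t).$$
Sum over $k$ and use $|a_1|\le\|f\|_p$. ∎

## 4. Theorem A for $p\ge2$

The lower bound is trivial, since $A_p(x)\ge1$. By (3) and continuity in $p$, it suffices to prove (1) with an absolute constant for $2<p\le4$.

Let $\nu=p/(p-2)\ge2$ be the exponent conjugate to $p/2$. We have $|P_k*g_k|^2\le P_k*|g_k|^2$. By Lemma 3 and duality, it is enough to show that
$$\sum_k\int_{\mathbb R}h_k|g_k|^2\,dt\ll\|f\|_p^2,\qquad h_k=P_k*h,$$
whenever $h\ge0$ and $\|h\|_{L^\nu(\mathbb R)}=1$. Since $|\sigma_k+it|^{-2}\ll(1+t^2)^{-1}$, translation invariance reduces this to
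$$\sum_k\int_0^1h_k(t)\,|d_k(\sigma_k+it)|^2dt\ll\|f\|_p^2. \tag{9}$$
In this section $\Phi$ and $W$ are formed with $\sigma=\frac12$.

**Step 1: a weight on the polytorus.** Let $h^*=\sup_kh_k$. The Hardy–Littlewood maximal theorem gives $\|h^*\|_\nu\ll1$, uniformly for $\nu\ge2$. For a dyadic interval $I\subset[0,1)$ of length $2^{-j}$, put
$$h_I=\inf_Ih_j>0,\qquad W_I=\sup_{t\in I}W_{0,j}(t).$$
Harnack's inequality gives $h_j\ll h_I$ on $I$. Lemma 1(i) with $\delta=0$ gives $\mathbb EW_I\ll|I|$.

For $l\in\mathbb Z$, let $\mathcal Q_l$ be the family of maximal dyadic intervals $I\subset[0,1)$ with $h_I>2^l$. These intervals are disjoint and lie in $\{h^*>2^l\}$. Define
$$H(z)=\sup_{l\in\mathbb Z}\ \sup_{I\in\mathcal Q_l}2^lW_I^{1/\nu}.$$
Then
$$\mathbb EH^\nu\le\sum_l2^{l\nu}\sum_{I\in\mathcal Q_l}\mathbb EW_I\ll\sum_l2^{l\nu}\,|\{h^*>2^l\}|\le2\|h^*\|_\nu^\nu .$$
Thus $\|H\|_\nu\ll1$.

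**Step 2: a pointwise bound.** Fix $k$ and $t\in[0,1)$. Let $I'\ni t$ be the dyadic interval of length $2^{-k}$, and choose $l$ with $2^l<h_{I'}\le2^{l+1}$. Then $h_k(t)\ll2^l$. Also $I'$ lies in some $I\in\mathcal Q_l$, of length $2^{-j}$ with $j\le k$.

Consider the analytic function
$$G(z)=U_k(z,t)\,\Phi_{0,j}(z,t)^{1/\nu}$$
of the variables $(z_q)_{q<y_k}$. At $z=w(\sigma_k+it)$, each factor of $\Phi_{0,j}$ equals $(1-q^{-1})/(1-q^{-1/2-\sigma_k})\ge1$. Cauchy–Schwarz on the Taylor coefficients of $G$, together with (4), gives
$$|d_k(\sigma_k+it)|^2\le|G(w(\sigma_k+it))|^2\le\prod_{q<y_k}(1-q^{-2\sigma_k})^{-1}\,\mathbb E|G|^2\ll2^k\,\mathbb E\big[|U_k(z,t)|^2W_I^{1/\nu}\big].$$
Consequently
$$h_k(t)\,|d_k(\sigma_k+it)|^2\ll2^k\,\mathbb E\big[H\,|U_k(z,t)|^2\big].$$

**Step 3: summation.** The weight $H$ does not depend on $k$ or $t$. Integrate in $t$ and sum over $k$. By Lemma 2, Hölder's inequality and (7), the left side of (9) is
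$$\ll\mathbb E\Big[H\sum V_k^2\Big]\le\|H\|_\nu\,\Big\|\sum V_k^2\Big\|_{p/2}\ll\|f\|_p^2 .\qquad∎$$

## 5. The upper bound for $p<2$

We replace the Poisson kernels by densities that still satisfy Jensen's inequality but overlap much less.

**Lemma 4.** *There is an absolute constant $R_0\ge1$ with the following property. Let $k\ge0$, $\sigma\in[\sigma_k,\frac12]$ and $R\ge R_0$. There are probability densities $\rho_t$, $0\le t\le1$, in the variables $(z_q)_{q<y_k}$, such that, with $Y=1+\int_0^1\rho_t\,dt$:*

(a) *$\log|G(w(\sigma+it))|\le\mathbb E[\rho_t\log|G|]$ for every polynomial $G$ in these variables;*

(b) *$\mathbb E[\rho_t\log(\rho_t/L_{0,k})]\le C(1+k/R^2)$;*

(c) *$\log\mathbb E[\rho_tY]\le C\big(R+k/R^2+\log(k+1)\big)$.*

*Proof.* For independent uniform variables $(\omega_q)_{q<y_k}$, put
$$X_j(\omega)=\sum_{q<y_j}r_q\omega_q,\qquad T=\Big\{\omega:\ \max_{j\le k}|X_j(\omega)|\le R\Big\},\qquad\vartheta=\mathbb P(T).$$
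We first prove the standard small-ball estimate
$$\log(1/\vartheta)\ll1+k/R^2. \tag{10}$$
The increments $X_{j+1}-X_j$ are independent and rotation invariant. By (4), their second moments are at most an absolute constant $C_0\ge1$. Take $R_0=\sqrt{8C_0}$ and $m=\lfloor R^2/(8C_0)\rfloor$. Split the increments into $\lceil k/m\rceil$ consecutive groups of at most $m$ terms.

By Kolmogorov's inequality, with probability at least $\frac12$ all partial sums within a given group have modulus at most $R/2$. Suppose the walk enters the group at a point $v$ with $|v|\le R/2$. By rotation invariance, with probability at least $\frac16$ the preceding event occurs and the total increment $u$ makes an angle at most $\pi/3$ with $-v$. (The angle condition is vacuous if $uv=0$.) In that case the walk stays in the disc of radius $R$ throughout the group, and
$$|v+u|^2\le|v|^2+|u|^2-|u||v|\le(R/2)^2 .$$
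Hence $\vartheta\ge6^{-\lceil k/m\rceil}$, which proves (10).

Using the change of variables (5), define
$$\rho_t(z)=\vartheta^{-1}\,\Pi_{0,k}(t)\,\mathbf 1_T(\omega(z,t)).$$
Under this density, $\omega$ is uniform on $T$. The set $T$ is invariant under $\omega\mapsto\lambda\omega$ for $|\lambda|=1$.

(a) For fixed $\omega$, the function
$$\lambda\mapsto G\Big(\Big(q^{-it}\frac{r_q+\lambda\omega_q}{1+r_q\lambda\omega_q}\Big)_q\Big)$$
is analytic near the closed unit disc and equals $G(w(\sigma+it))$ at $\lambda=0$. Apply the sub-mean value inequality to the logarithm of its modulus. Then average over $\omega\in T$ and use the invariance of $T$.

(b) By (6), on the support of $\rho_t$,
$$\log(\rho_t/L_{0,k})=\log(1/\vartheta)+2\sum_{q<y_k}\log|1+r_q\omega_q| .$$
The sum has mean zero on each circle $\{\lambda\omega:|\lambda|=1\}$, and hence on $T$. Now use (10).

(c) For $t\ne t'$ in $[0,1]$, let $j=\min\big(k,\lceil\log_2(1/|t-t'|)\rceil\big)$. We have
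$$\rho_t\le\vartheta^{-1}\,\Xi_t\,\Pi_{j,k}(t),\qquad \Xi_t:=\Pi_{0,j}(t)\,\mathbf 1_{\{|X_j(\omega(z,t))|\le R\}},$$
and similarly for $t'$. By (5) and (6), with $\omega$ uniform,
$$\mathbb E\,\Xi_t^2=L_{0,j}\,\mathbb E_\omega\Big[\mathbf 1_{\{|X_j|\le R\}}\prod_{q<y_j}|1+r_q\omega_q|^2\Big]\le L_{0,j}\,e^{2R}\prod_{q<y_j}\mathbb E_\omega\big|(1+r_q\omega_q)e^{-r_q\omega_q}\big|^2 .$$
Since $(1+u)e^{-u}=1-u^2/2+\cdots$, Parseval's identity shows that each factor in the last product is $1+O(r_q^4)$. Thus $\mathbb E\,\Xi_t^2\ll2^je^{2R}$.

By independence, Cauchy–Schwarz and Lemma 1(ii) (which is not needed when $j=k$),
$$\mathbb E[\rho_t\rho_{t'}]\le\vartheta^{-2}\,\mathbb E[\Xi_t\Xi_{t'}]\;\mathbb E[\Pi_{j,k}(t)\Pi_{j,k}(t')]\ll\vartheta^{-2}e^{2R}\min\big(2^k,|t-t'|^{-1}\big).$$
Integrating in $t'$ gives $\mathbb E[\rho_tY]\ll(k+1)\vartheta^{-2}e^{2R}$. Now use (10). ∎

We now prove the upper bound in Theorem A for $p<2$. Let $K$ be least with $y_K>x$, so that $K\asymp\log\log x$. Let $F$ depend only on $(z_q)_{q<y_K}$.

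**The case $0<p\le3/2$.** Here $\Delta\asymp K^{1/3}$. Apply Lemma 4 with $k=K$, $\sigma=\frac12$ and $R=R_0+K^{1/3}$. By (a), Jensen's inequality and (c),
$$|f(\tfrac12+it)|^p\le\exp\mathbb E\big[\rho_t\log|F|^p\big]\le\mathbb E[\rho_tY]\;\mathbb E\Big[\frac{\rho_t}{Y}|F|^p\Big]\le e^{CK^{1/3}}\,\mathbb E\Big[\frac{\rho_t}{Y}|F|^p\Big].$$
Integrate in $t$ and use $\int_0^1\rho_t\,dt\le Y$.

**The case $3/2<p<2$.** Put $\eta=1-p/2$, so that $\Delta\asymp(\eta^2K)^{1/3}$. For $k<K$, apply Lemma 4 with $\sigma=\sigma_k$ and $R=R_0+(K/\eta)^{1/3}$. On the support of $\rho_t$, let
$$\Gamma_t=(L_{0,k}/\rho_t)^{p/2}\,Y^{-\eta}.$$
By (b), (c) and Jensen's inequality,
$$-\mathbb E[\rho_t\log\Gamma_t]\le C\big(1+K/R^2+\eta R+\eta\log K\big)\le C'(1+\Delta).$$
Apply (a) to $U_k(\cdot,t)$ and use Jensen's inequality once more:
$$|d_k(\sigma_k+it)|^p\ll e^{C\Delta}\,\mathbb E\big[\rho_t\Gamma_t|U_k|^p\big]=e^{C\Delta}\,\mathbb E\big[(L_{0,k}|U_k|^2)^{p/2}(\rho_t/Y)^\eta\big].$$
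Hölder's inequality in $t$ and Lemma 2 now give
$$\int_0^1|d_k(\sigma_k+it)|^pdt\ll e^{C\Delta}\,\mathbb E\Big(L_{0,k}\int_0^1|U_k|^2dt\Big)^{p/2}\ll e^{C\Delta}\,\mathbb EV_k^p .$$

Vertical translation of $f$ does not change $\mathbb EV_k^p$, so the same bound holds on every unit interval. Since $p\ge3/2$, it follows that $\|g_k\|_{L^p(\mathbb R)}^p\ll e^{C\Delta}\,\mathbb EV_k^p$. Using $p\le2$, Hölder's inequality in $k$, and (7),
$$\int_{\mathbb R}\Big(\sum_{k<K}|P_k*g_k|^2\Big)^{p/2}dt\le\sum_{k<K}\|g_k\|_{L^p(\mathbb R)}^p\ll e^{C\Delta}K^\eta\,\mathbb E\Big(\sum V_k^2\Big)^{p/2}\ll e^{C\Delta}K^\eta\|f\|_p^p .$$
Finally $\eta\log K\ll\Delta$, and Lemma 3 completes the proof. ∎

## 6. The lower bound for $p<2$

Throughout this section $\sigma=\frac12$. Let $\tau_4(n)$ denote the Dirichlet coefficients of $\zeta^4$.

**Proposition 5.** *There are absolute constants $c_1,C_1>0$ with the following property. For $\frac12\le p<2$ and $J\in\mathbb N$, there are an integer $k$ with $J\le k\le C_1J^3(2-p)^{-2}$ and a Dirichlet series $f=\sum a_nn^{-s}$, involving only primes below $y_k$, such that $|a_n|\le2^k\tau_4(n)n^{-1/2}$ and*
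$$\int_0^1|f(\tfrac12+it)|^pdt\ge c_1\big(1+e^J\|f\|_p^p\big). \tag{11}$$

Only finitely many primes occur, so the coefficient bound implies $\sum|a_n|<\infty$.

*Proof.* We pass from the exponent $p$ to the exponent $2$ in $J$ small steps, gaining a constant factor at each step. Put
$$\delta=\frac{\log(2/p)}{2J},\qquad\gamma=e^{-2\delta},\qquad p_i=pe^{2i\delta}\quad(0\le i\le J),\qquad\beta_i=\frac{e^\delta}{p_i}\quad(1\le i\le J).$$
Then $p_0=p$, $p_J=2$, $\frac{2-p}{4J}\le\delta<1$, $\frac14\le\gamma<1$ and $0<\beta_i\le2$. Let $m=\lceil C_2\delta^{-2}\rceil$, where $C_2$ is a large absolute constant, and let $k=Jm$. This $k$ has the required size.

Let $\mathcal D_i$ be the family of dyadic subintervals of $[0,1)$ of length $2^{-im}$. For $I\in\mathcal D_i$ with $i\ge1$, put
$$W_I=\sup_{t\in I}W_{(i-1)m,\,im}(t).$$
For $I\in\mathcal D_{i-1}$, sums over $I'$ below run over the $2^m$ intervals of $\mathcal D_i$ contained in $I$.

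**Step 1: the gain in one step.** We claim that
$$\mathbb E\Big(\sum_{I'}W_{I'}^{e^\delta}\Big)^\gamma\le e^{-4}. \tag{12}$$
Let $X=\sum_{I'}\Psi_\delta(W_{I'})$. For $v\le1$ we have $v^{e^\delta}\le\Psi_\delta(v)$. For $v>1$ we have $v^{\gamma e^\delta}=v^{e^{-\delta}}\le\Psi_\delta(v)$. Splitting the sum accordingly and using subadditivity of $v\mapsto v^\gamma$,
$$\Big(\sum_{I'}W_{I'}^{e^\delta}\Big)^\gamma\le X^\gamma+X .$$
Lemma 1(i) gives $\mathbb EX\ll(\delta^2m)^{-1/4}\le C_2^{-1/4}$. Since $\mathbb EX^\gamma\le(\mathbb EX)^\gamma$ and $\gamma\ge\frac14$, (12) holds once $C_2$ is large enough.

**Step 2: iteration.** Define $Z_I=1$ for $I\in\mathcal D_J$, and recursively
$$Z_I=\Big(\sum_{I'}W_{I'}^{2\beta_i}Z_{I'}^2\Big)^{1/2}\qquad(I\in\mathcal D_{i-1}).$$
Let $\lambda_i=\max_{I\in\mathcal D_i}(\mathbb EZ_I^{p_i})^{1/p_i}$, so that $\lambda_J=1$. Since $p_i\le2$, for $I\in\mathcal D_{i-1}$ we have
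$$Z_I^{p_{i-1}}=(Z_I^{p_i})^\gamma\le\Big(\sum_{I'}W_{I'}^{e^\delta}Z_{I'}^{p_i}\Big)^\gamma .$$
The $Z_{I'}$ depend only on primes $q\ge y_{im}$, and the $W_{I'}$ only on primes $q<y_{im}$. Integrate first over the former variables, using concavity of $v\mapsto v^\gamma$, and then apply (12). This gives
$$\mathbb EZ_I^{p_{i-1}}\le e^{-4}\lambda_i^{p_{i-1}}.$$
Hence $\lambda_{i-1}\le e^{-2}\lambda_i$, and so
$$\mathbb EZ_{[0,1)}^p\le e^{-2Jp}\le e^{-J}. \tag{13}$$

**Step 3: the test function.** For $I\in\mathcal D_J$ with left endpoint $t_I$, define
$$G_I(z)=\prod_{i=1}^J\Phi_{(i-1)m,\,im}(z,t_I)^{2\beta_i}.$$
Unwinding the recursion shows that $\sum_I|G_I|^2\le Z_{[0,1)}^2$ on the torus.

We have $G_I(w(\frac12+it_I))=1$. The derivative in $t$ of $\log|G_I(w(\frac12+it))|$ is $O\big(\sum_{q<y_k}q^{-1}\log q\big)=O(2^k)$. Therefore
$$|G_I(w(\tfrac12+it))|\gg1\qquad(t\in I). \tag{14}$$

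Let $F=\sum_I\pm G_I$ with independent uniform signs, and let $f(s)=F(w(s))$. For any complex numbers $u_I$,
$$\tfrac12\max_I|u_I|^p\le\operatorname{Avg}_\pm\Big|\sum_I\pm u_I\Big|^p\le\Big(\sum_I|u_I|^2\Big)^{p/2}.$$
By (13), the average of $e^J\|f\|_p^p$ is at most $1$. By (14), the average of $\int_0^1|f(\frac12+it)|^pdt$ is at least an absolute constant $2c_1$. Hence some choice of signs satisfies (11).

The coefficient bound holds because there are $2^k$ intervals and $0<2\beta_i\le4$. ∎

**End of the proof of Theorem A.** Let $\frac12\le p<2$, and let $K$ be greatest with $y_K\le x$. Take
$$J=\big\lfloor\big((2-p)^2K/C_1\big)^{1/3}\big\rfloor. \tag{15}$$
If $J=0$, then $\Delta\ll1$, and $A_p(x)\ge1$ suffices. Otherwise Proposition 5 applies with $k\le K$. Approximating $f$ uniformly by its partial sums gives $A_p(x)\ge c_1e^J\ge ce^{c\Delta}$.

For $p<\frac12$, choose $\ell\in\mathbb N$ with $\ell p\in[\frac12,1]$ and use (3). ∎

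## 7. Proofs of Theorem B and Corollary C

**Proof of Theorem B.** *Bounds for $B_p$.* The upper bound follows from $B_p(N)\le A_p(N)$.

For the lower bound we may assume $p\ge\frac12$, by (3). Let $K$ be greatest with $4^K\le\log N$, define $J$ by (15), and take $f$ and $k\le K$ from Proposition 5. With $\lambda=2^{-k-2}$, Rankin's trick gives
$$\sum_{n>N}\big(|a_n|^2+|a_n|n^{-1/2}\big)\le2\cdot4^kN^{-\lambda}\prod_{q<y_k}\sum_{l\ge0}\frac{\tau_4(q^l)^2}{q^{l(1-\lambda)}}\le\exp\big(CK-2^{K-2}\big),$$
because each Euler factor is $1+O(1/q)$.

Let $f_N$ be the $N$-th partial sum of $f$. For large $N$, both $\|f-f_N\|_p\le\|f-f_N\|_2$ and $\sup_t|(f-f_N)(\frac12+it)|$ are at most $e^{-K^2}$. Using $J\le K$ and $|u+v|^p\le2(|u|^p+|v|^p)$, we deduce from (11) that
$$\int_0^1|f_N(\tfrac12+it)|^pdt\ge\frac{c_1}2+\frac{c_1}4e^J\|f_N\|_p^p-o(1).$$
Thus $B_p(N)\ge c_1e^J/4$ for large $N$, and $J\asymp_p(\log\log N)^{1/3}$.

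*Bounds for $M_p$.* Write $[g]_\sigma=\sup_u\int_u^{u+1}|g(\sigma+it)|^pdt$. If $g$ is entire and bounded in a half-plane with vertical boundary, then $|g|^p$ is majorised there by its Poisson integral. So $[g]_\sigma$ on any interior line is at most its value on the boundary line.

Apply this to $N^sf(s)$ in $\operatorname{Re}s\le\frac12+\varepsilon$, where $f$ has length $N$. It gives $B_p(N)\le N^{p\varepsilon}M_p(\varepsilon)$. Taking $N=\lfloor e^{1/\varepsilon}\rfloor$ proves the lower bound.

For the upper bound, let $f$ be a polynomial with $\|f\|_p\le1$, and write $f=a_1+\sum d_k$ as in Section 3. The function $\mathbb E_kF$ is obtained from $F$ by setting some variables equal to zero. By subharmonicity, $\|\mathbb E_kF\|_p\le1$ for every $p>0$. Hence $|a_1|\le1$ and $\|d_k\|_p^p\le4$.

Applying the observation above to $y_k^sd_k(s)$ in $\operatorname{Re}s\ge\frac12$, and then Theorem A, we get
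$$[d_k]_{1/2+\varepsilon}\le y_k^{-p\varepsilon}[d_k]_{1/2}\ll\exp\big(Ck^{1/3}-p\varepsilon2^k\log2\big).$$
Since $|\sum u_k|\ll\max_k(k+1)^2|u_k|$, it follows that
$$M_p(\varepsilon)\ll1+\sum_{k\ge0}(k+1)^4\exp\big(Ck^{1/3}-p\varepsilon2^k\log2\big).$$
The terms with $2^k\le\varepsilon^{-2}$ contribute at most $\exp\big(O((\log(1/\varepsilon))^{1/3})\big)$. In the remaining terms $\varepsilon2^k\ge2^{k/2}$, so they contribute $O_p(1)$. ∎

**Proof of Corollary C.** Bayart [Ba] proved, for $1\le p<\infty$, that $\varphi\in\mathscr G$ is necessary for boundedness on $\mathscr H^p$, and sufficient when $c_0\ge1$. He also showed that evaluation at $s$ has norm $\zeta(2\operatorname{Re}s)^{1/p}$.

Let $\varphi\in\mathscr G$ have $c_0=0$, so that $\varphi$ maps $\{\operatorname{Re}s>0\}$ into $\{\operatorname{Re}s>\frac12\}$. After a vertical translation, $\varphi(+\infty)=\frac12+\alpha$. We use the standard subordination argument [GH, BB].

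For a polynomial $f$, let $u\ge|f|^p$ be the Poisson integral of $|f(\frac12+it)|^p$. Then $u\circ\varphi$ is bounded and harmonic in the right half-plane, and tends uniformly to $u(\frac12+\alpha)$ as $\operatorname{Re}s\to\infty$. Its mean on every vertical line is therefore $u(\frac12+\alpha)$. Applying Theorem A on each unit interval,
$$\|f\circ\varphi\|_p^p\le\int_{\mathbb R}|f(\tfrac12+it)|^p\frac{\alpha\,dt}{\pi(\alpha^2+t^2)}\ll\big(1+\alpha^{-1}\big)\|f\|_p^p .$$
This extends to $\mathscr H^p$ by density.

Conversely, $|f(\varphi(+\infty))|\le\|f\circ\varphi\|_p$ gives $\|\mathscr C_\varphi\|^p\ge\zeta(1+2\alpha)\gg1+\alpha^{-1}$. Finally, Brevig's bounds
$$\max\big(2/\alpha,\zeta(1+2\alpha)\big)\le\|K_\alpha\|\le\max\big(2/\alpha,\zeta(1+\alpha)\big),$$
quoted in [BPP, §1.2], show that $\|K_\alpha\|\asymp1+\alpha^{-1}$. ∎
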